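\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\diam}{diam}

\title[Distinct distances in normed spaces]{On the number of distinct distances in finite-dimensional normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N(d,k)$ be the maximal number of points that can be placed in a $d$-dimensional normed space so that at most $k$ nonzero distances occur among them. A cubic grid in $\ell_\infty^d$ gives $N(d,k)\geq (k+1)^d$, and Swanepoel conjectured in 1999 that equality holds. Earlier upper bounds are $2^{kd}$ and powers of $k$ whose exponent is exponential in $d$.

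We prove that
\[
N(d,k)\leq (16^dk+1)^d
\]
for all $d$ and $k$. Hence the least number of distinct distances among $n$ points of a $d$-dimensional normed space is of order $n^{1/d}$, for every fixed $d$. We also prove Swanepoel's conjecture for two-distance sets, that is, $N(d,2)=3^d$, and we replace the bound $2^{kd}$ by $(5k)^{8d\sqrt k}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1971 C.~M.~Petty \cite{Petty}, building on work of Danzer and Gr\"unbaum \cite{DG}, determined how large an equilateral set in a normed space can be. Throughout the paper normed spaces are real, and $\#S$ is the cardinality of $S$.

\begin{thm}[Equilateral sets in normed spaces \cite{Petty}]\label{thm:petty}
If all the nonzero distances in a subset $S$ of a $d$-dimensional normed space are equal, then $\#S\leq 2^d$.
\end{thm}

F\"uredi, Lagarias and Morgan \cite{FLM} gave a short proof by comparing volumes. If the common distance is $1$, the balls of diameter $1$ centered at the points of $S$ do not overlap, and their union has diameter at most $2$. The same reasoning gives
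\begin{equation}\label{eq:ratio}
\#S\leq (1+\mu)^d
\end{equation}
for any finite set whose largest distance is at most $\mu$ times its smallest nonzero distance \cite{Sw99}. This estimate is efficient when $S$ lives at a single scale, and it deteriorates when many scales are present.

\medskip

Call $S$ a \emph{$k$-distance set} if at most $k$ nonzero distances occur between its points, and let $N(d,k)$ be the largest cardinality of a $k$-distance set in any $d$-dimensional normed space. The grid $\{0,1,\dots,k\}^d\subset \ell_\infty^d$ shows that
\begin{equation}\label{eq:grid}
N(d,k)\geq (k+1)^d.
\end{equation}
Swanepoel \cite{Sw99} conjectured that \eqref{eq:grid} is an equality. Equivalently, $n$ points should determine at least $n^{1/d}-1$ distinct distances, whatever the norm. This is the form taken by Erd\H{o}s's distinct distances problem \cite{Erdos} when the norm is arbitrary. Theorem \ref{thm:petty} is the case $k=1$. Swanepoel verified the conjectured bound in $\ell_\infty^d$, and he settled the planar case.

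\begin{thm}[Few-distance sets in normed planes \cite{Sw99}]\label{thm:plane}
$N(2,k)=(k+1)^2$.
\end{thm}

For $d\geq 3$, the available estimates are far from \eqref{eq:grid}. It was shown in \cite{Sw99} that
\begin{equation}\label{eq:old}
N(d,k)\leq \min\left\{2^{kd},\ (k+1)^{(11^d-9^d)/2}\right\},
\end{equation}
and Polyanskii \cite{Pol} improved the second bound to $k^{O(3^dd)}$ for $k\geq2$. See the survey \cite{Sw18} for more on the problem. To the best of our knowledge, the exponent of growth of $N(d,k)$ in $k$ has not been determined for any $d\geq 3$. Our main result gives the exact order of growth in every dimension.

\begin{thm}[Optimal order of the number of distinct distances]\label{thm:main}
For all $d,k\geq 1$,
\begin{equation}\label{eq:main}
N(d,k)\leq (16^dk+1)^d.
\end{equation}
More precisely, every set $S$ of $n\geq2$ points in a $d$-dimensional normed space contains a point $v$ such that
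\begin{equation}\label{eq:pinned}
\#\{\|x-v\|\colon\, x\in S\setminus\{v\}\}\geq 16^{-d}\,(n^{1/d}-1).
\end{equation}
\end{thm}

By \eqref{eq:grid}, only the factor $16^{-d}$ in \eqref{eq:pinned} can be improved. In particular,
\[
\lim_{k\to\infty}\frac{\log N(d,k)}{\log k}=d.
\]
When the dimension is large compared with $k$, estimate \eqref{eq:main} is weaker than $2^{kd}$. We improve the latter bound as well. For two-distance sets, where \eqref{eq:old} gives $4^d$, we obtain the conjectured value.

\begin{thm}[Optimal bound for two-distance sets]\label{thm:two}
$N(d,2)=3^d$ for every $d$. More generally, $N(d,k)\leq 3^dN(d,k-2)$ for every $k\geq 2$, where $N(d,0)=1$.
\end{thm}

\begin{thm}[Subexponential dependence on $k$ in all dimensions]\label{thm:high}
For all $d,k\geq 1$,
\[
N(d,k)\leq (5k)^{8d\sqrt k}.
\]
\end{thm}

We do not obtain the exact value of $N(d,k)$ when both $d$ and $k$ are at least $3$. The bounds above are compared in Section \ref{sec:numerics}.

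Our strategy for Theorem \ref{thm:high} comes from Dall'Ara's work on the Vitali covering lemma \cite{DallAra}. There, a sharp estimate for congruent cubes is transferred to cubes of arbitrary sizes by pigeonholing to a large sub-collection whose scales are lacunary and barely interact. Here the single-scale estimate is \eqref{eq:ratio}. In the proof of Theorem \ref{thm:two} only two scales need to be treated, and no pigeonholing of scales is required. For Theorem \ref{thm:main} we work in the dual space, where lacunary scales are introduced by hand, as weights on norming functionals.

\section{Lacunary weights in the dual space and proof of the main theorem}\label{sec:main}

Let $X$ be a normed space of dimension $d$, let $K$ be its closed ball with center $0$ and radius $1/2$, and write $|A|$ for the Lebesgue measure of $A\subseteq X$. The Brunn--Minkowski inequality states that $|A+B|^{1/d}\geq |A|^{1/d}+|B|^{1/d}$ for nonempty compact sets $A,B$ (see \cite{Gardner}). In particular,
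\begin{equation}\label{eq:BM}
|\theta A-(1-\theta)A|\geq |A|\qquad (0\leq\theta\leq 1).
\end{equation}
Since $\frac12A-\frac12A\subseteq(\diam A)K$, this implies the isodiametric inequality
\begin{equation}\label{eq:iso}
|A|\leq (\diam A)^d\,|K|.
\end{equation}

We deduce Theorem \ref{thm:main} from two lemmas. The first one is the volume argument recalled in the introduction, with multiplicities allowed.

\begin{lem}[A single scale]\label{lem:single}
Let $S$ be a nonempty finite set, let $r,\mu>0$, and let $p\colon S\to X$ satisfy $\diam p(S)\leq \mu r$. Then there is $S'\subseteq S$ with
\[
\#S'\geq (1+\mu)^{-d}\,\#S\qquad\text{and}\qquad \diam p(S')<r.
\]
In particular, if $\|p(x)-p(y)\|\geq r$ whenever $x\neq y$, then $\#S\leq (1+\mu)^d$.
\end{lem}

\begin{proof}
Each ball $p(x)+rK$ has measure $r^d|K|$. By \eqref{eq:iso}, their union has measure at most $(1+\mu)^dr^d|K|$. Hence some point is interior to $p(x)+rK$ for at least $(1+\mu)^{-d}\#S$ elements $x$. These elements form the required set $S'$.
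\end{proof}

For each nonzero $w\in X$, fix a norming functional $\varphi_w\in X^*$, so that $\|\varphi_w\|=1$ and $\varphi_w(w)=\|w\|$. The second lemma concerns the following configurations.

\begin{definition}[Flat chains]\label{def:chain}
A \emph{flat chain of length $m$} consists of nonempty sets $X\supseteq S_0\supset S_1\supset\dots\supset S_m$ and points $v_i\in S_{i-1}\setminus S_i$ such that, for $1\leq i\leq m$,
\begin{enumerate}
\item[(a)] $\|x-v_i\|$ takes the same value for all $x\in S_i$;
\item[(b)] the set $G_i(S_i)\subseteq X^*$ has diameter at most $1/6$, where
\[
G_i(x):=\sum_{j=1}^i3^{i-j}\varphi_{x-v_j}.
\]
\end{enumerate}
We also set $G_0:=0$.
\end{definition}

Sequences of points satisfying (a) alone were studied by Nasz\'odi, Pach and Swanepoel \cite{NPS} and by Polyanskii \cite{Pol}. They can have length exponential in $d$, as the vertices of a cube in $\ell_\infty^d$ show. Condition (b) rules this out.

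\begin{lem}[Flat chains are short]\label{lem:chain}
Every flat chain in $X$ has length at most $d$.
\end{lem}

\begin{proof}
Given a flat chain of length $m$, fix $x\in S_m$ and put
\[
\psi_i:=\varphi_{x-v_i},\qquad u_i:=\frac{x-v_i}{\|x-v_i\|}\qquad (1\leq i\leq m).
\]
Then $\psi_i(u_i)=1$ and $|\psi_j(u_i)|\leq 1$ for all $i,j$. It suffices to show that $\psi_1,\dots,\psi_m$ are linearly independent.

If $j<i$, then both $x$ and $v_i$ belong to $S_j$, so $\|x-v_j\|=\|v_i-v_j\|$ by (a). Therefore
\begin{align*}
\varphi_{x-v_j}(x-v_i)&=\|x-v_j\|-\varphi_{x-v_j}(v_i-v_j)\geq 0,\\
\varphi_{v_i-v_j}(x-v_i)&=\varphi_{v_i-v_j}(x-v_j)-\|v_i-v_j\|\leq 0.
\end{align*}
Using these signs, and then (b) for the points $x,v_i\in S_{i-1}$, we find
\begin{equation}\label{eq:flat}
\sum_{j<i}3^{i-j}|\psi_j(u_i)|
=3\,G_{i-1}(x)(u_i)
\leq 3\,\bigl(G_{i-1}(x)-G_{i-1}(v_i)\bigr)(u_i)\leq \frac12.
\end{equation}
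For $i=1$ the sum is empty, and \eqref{eq:flat} holds trivially.

Suppose that $\sum_jc_j\psi_j=0$ with coefficients not all zero. Choose $i$ maximizing $3^i|c_i|$, so that $c_i\neq0$ and $|c_j|\leq 3^{i-j}|c_i|$ for all $j$. Evaluating the relation at $u_i$ and dividing by $|c_i|$, we get from \eqref{eq:flat}
\[
1\leq \sum_{j<i}3^{i-j}|\psi_j(u_i)|+\sum_{j=i+1}^m3^{i-j}<\frac12+\frac12,
\]
a contradiction.
\end{proof}

It remains to build a long flat chain inside a large set with few distances. The weights in $G_i$ span $i$ different scales. However, the recursion $G_i(x)=3G_{i-1}(x)+\varphi_{x-v_i}$ lets us maintain (b) with one application of the single-scale lemma at each step.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S\subset X$ be a finite set such that each $v\in S$ has at most $k$ distinct distances to the other points of $S$, and put $M:=16^dk$. Both \eqref{eq:main} and \eqref{eq:pinned} follow if we show that $\#S\leq (M+1)^d$.

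Start from $S_0:=S$. Suppose that a flat chain of length $i-1$ has been constructed and that $\#S_{i-1}\geq 2$. Pick any $v_i\in S_{i-1}$. By the pigeonhole principle, $\|x-v_i\|$ is constant on a set $E\subseteq S_{i-1}\setminus\{v_i\}$ with at least $(\#S_{i-1}-1)/k$ elements. By the recursion for $G_i$,
\[
\diam G_i(E)\leq 3\cdot\frac16+2=15\cdot\frac16.
\]
Apply Lemma \ref{lem:single} in $X^*$ to the map $G_i\colon E\to X^*$, with $r=1/6$ and $\mu=15$. It gives a set $S_i\subseteq E$ that extends the chain and satisfies
\begin{equation}\label{eq:step}
\#S_i\geq \frac{\#S_{i-1}-1}{M}.
\end{equation}

Now assume that $\#S>(M+1)^d$. Since $(M+1)^t-1\geq M(M+1)^{t-1}$ for $t\geq 1$, induction and \eqref{eq:step} give $\#S_i>(M+1)^{d-i}$ for $0\leq i\leq d$. In particular $\#S_d\geq 2$, so the construction can be performed once more. This produces a flat chain of length $d+1$, contradicting Lemma \ref{lem:chain}.
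\end{proof}

\section{Reduction to a single scale and proof of the high-dimensional bounds}\label{sec:high}

The bound $2^{kd}$ of \cite{Sw99} is obtained by splitting a set into well-separated clusters, and multiplying the number of clusters by the size of the largest one. We instead magnify the clusters of all sizes to a common scale, and apply Lemma \ref{lem:single} to the resulting configuration. The magnification may bring distant points together, but only when certain pairs of scales are both present. We avoid those pairs by pigeonholing.

\medskip

Fix a set $S\subset X$ with exactly $k\geq 1$ nonzero distances $\rho_1<\dots<\rho_k$. It is finite by \eqref{eq:ratio}. Put
\[
\rho_0:=0,\qquad g_i:=\rho_i-\rho_{i-1}\quad(1\leq i\leq k),\qquad \lambda:=2k+1.
\]
For $j\in\Z$, join two points of $S$ if their distance is at most $\lambda^j$, and call the connected components of this graph the \emph{$j$-clusters}. The \emph{level} of a pair of distinct points of $S$ is the least $l$ such that they lie in the same $l$-cluster. We use three elementary properties.
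\begin{enumerate}
\item Each $j$-cluster is a union of $(j-1)$-clusters.
\item Suppose that $x,x'$ lie in one $j$-cluster and $y,y'$ lie in one $j$-cluster. If $\|x-y\|=\rho_m$ and $\|x'-y'\|=\rho_n$ with $0\leq m<n$, then $g_i\leq\lambda^j$ for $m<i\leq n$.
\item Each $j$-cluster has diameter at most $\sum_{i\colon g_i\leq\lambda^j}g_i\leq k\lambda^j$. Consequently, the distance of a pair of level $l$ lies in $(\lambda^{l-1},\lambda^{l+1}]$.
\end{enumerate}
Property (1) is immediate. For (2), move $x$ to $x'$ and then $y$ to $y'$ within $S$, by steps of length at most $\lambda^j$. The distance between the two moving points stays in $\{\rho_0,\dots,\rho_k\}$ and changes by at most $\lambda^j$ at each step, and it has to jump over every interval $(\rho_{i-1},\rho_i)$ with $m<i\leq n$. Taking $y=y'=x$ in (2) gives the diameter bound in (3).

\begin{definition}[Interacting levels and lacunary subsets]\label{def:interact}
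Two integers $j<l$ \emph{interact} if, for some $1\leq i\leq k$,
\[
\lambda^{j-2}<g_i\leq\lambda^j\qquad\text{and}\qquad \lambda^{l-1}<\rho_i\leq\lambda^{l+1}.
\]
A subset $S'\subseteq S$ is \emph{lacunary} if no two of the levels of its pairs interact. Clusters and levels always refer to the whole set $S$.
\end{definition}

Theorem \ref{thm:high} is a consequence of the following reduction.

\begin{thm}[Reduction to a single scale]\label{thm:reduction}
Suppose that $\Z$ can be colored with $J$ colors so that interacting integers have different colors. Then
\begin{equation}\label{eq:reduction}
\#S\leq (1+2\lambda^2)^{Jd}\leq (5k)^{2Jd}.
\end{equation}
\end{thm}

For example, suppose that $g_i\geq\lambda^{-A}\rho_i$ for all $i$, where $A$ is a positive integer. Then interacting integers differ by at most $A$, and we may color by residue classes modulo $A+1$, as in \cite{DallAra}. This gives $\#S\leq(5k)^{2(A+1)d}$, however large $\rho_k/\rho_1$ is.

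\begin{lem}[Lacunary subsets]\label{lem:lacunary}
If $S'\subseteq S$ is lacunary, then $\#S'\leq(1+2\lambda^2)^d$.
\end{lem}

\begin{proof}
Let $I$ be the finite set of levels of pairs in $S'$. For each $j\in I$ choose one point in every $j$-cluster, and let $a_j(x)$ be the point chosen in the $j$-cluster of $x$. Define
\[
p(x):=\sum_{j\in I}\lambda^{1-j}\bigl(x-a_j(x)\bigr)\qquad (x\in S').
\]
(Superposing rescaled copies of separated scales is a device familiar from Assouad's embedding theorem \cite{Assouad}.) We prove two estimates.

\smallskip
\noindent\emph{(i) $\|p(x)\|\leq\lambda^2/2$ for all $x\in S'$.} By property (3),
\[
\|p(x)\|\leq\sum_{i=1}^k\ \sum_{j\colon\lambda^j\geq g_i}\lambda^{1-j}g_i\leq k\,\frac{\lambda^2}{\lambda-1}=\frac{\lambda^2}{2}.
\]

\smallskip
\noindent\emph{(ii) $\|p(x)-p(y)\|\geq1/2$ for distinct $x,y\in S'$.} Let $l\in I$ be the level of the pair $x,y$. Since $a_j(x)=a_j(y)$ for $j\geq l$, we have
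\[
p(x)-p(y)=\Bigl(\sum_{j\in I}\lambda^{1-j}\Bigr)(x-y)-\sum_{j\in I,\ j<l}\lambda^{1-j}\bigl(a_j(x)-a_j(y)\bigr).
\]
By the triangle inequality,
\begin{equation}\label{eq:sep}
\|p(x)-p(y)\|\geq\lambda^{1-l}\|x-y\|-\sum_{j\in I,\ j<l}\lambda^{1-j}e_j,
\end{equation}
where $e_j:=\|a_j(x)-a_j(y)\|-\|x-y\|$. The first term on the right exceeds $1$ by property (3).

Fix $j\in I$ with $j<l$ and $e_j>0$. Write $\|x-y\|=\rho_m$ and $\|a_j(x)-a_j(y)\|=\rho_n$, so that $e_j=\sum_{m<i\leq n}g_i$. By property (1), the pair $a_j(x),a_j(y)$ also has level $l$. Hence, for $m<i\leq n$, property (3) gives $\rho_i\in(\lambda^{l-1},\lambda^{l+1}]$, and property (2) gives $g_i\leq\lambda^j$. Since $j$ and $l$ do not interact, all these gaps are in fact at most $\lambda^{j-2}$. It follows that
\[
\sum_{j\in I,\ j<l}\lambda^{1-j}e_j\leq\sum_{i=1}^k\ \sum_{j\colon\lambda^{j-2}\geq g_i}\lambda^{1-j}g_i\leq\frac{k}{\lambda-1}=\frac12.
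\]
Together with \eqref{eq:sep}, this proves (ii).

\smallskip
The conclusion follows from Lemma \ref{lem:single} with $r=1/2$ and $\mu=2\lambda^2$.
\end{proof}

To prove Theorem \ref{thm:reduction}, we need a large subset whose levels all have the same color. Cardinalities multiply across scales, so the pigeonhole principle takes a multiplicative form. For two colors it is the familiar fact that a cograph on $n$ vertices has a clique or an independent set of size at least $\sqrt n$.

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
For a cluster $C$ and a color $c$, let $n_c(C)$ be the largest size of a subset of $C$ in which the level of every pair has color $c$. We claim that
\begin{equation}\label{eq:product}
\#C\leq\prod_{c=1}^Jn_c(C).
\end{equation}
We argue by induction on $\#C$, the case of a single point being trivial. If $\#C\geq2$, let $l$ be the largest level of a pair in $C$, and let $b$ be its color. Then $C$ splits into $(l-1)$-clusters $C_1,\dots,C_t$ with $t\geq2$, and any two points in different parts form a pair of level $l$. Thus $n_b(C)\geq\sum_sn_b(C_s)$, while $n_c(C)\geq n_c(C_s)$ for all $c$ and $s$. Consequently,
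\[
\prod_{c=1}^Jn_c(C)\geq\sum_{s=1}^t\prod_{c=1}^Jn_c(C_s)\geq\sum_{s=1}^t\#C_s=\#C.
\]

The subsets in the definition of $n_c(S)$ are lacunary, so $n_c(S)\leq(1+2\lambda^2)^d$ by Lemma \ref{lem:lacunary}. Now \eqref{eq:product} with $C=S$ gives the first inequality in \eqref{eq:reduction}. The second holds because $\lambda\leq3k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
The bound increases with $k$, so we may assume that $S$ has exactly $k$ nonzero distances. In Definition \ref{def:interact}, each index $i$ allows two values of $j$ and two values of $l$. Hence there are at most $4k$ interacting pairs. Take a coloring as in Theorem \ref{thm:reduction} with $J$ minimal. Any two colors are joined by an interacting pair, since otherwise they could be merged. Therefore
\begin{equation}\label{eq:J}
J(J-1)\leq8k.
\end{equation}
In particular $J\leq1+\sqrt{8k}\leq4\sqrt k$, and \eqref{eq:reduction} gives the result.
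\end{proof}

For Theorem \ref{thm:two} we magnify each cluster about all of its points at once, instead of about a single chosen point. The Brunn--Minkowski inequality then allows us to halve the displacements without losing volume, and this yields the sharp constant.

\begin{proof}[Proof of Theorem \ref{thm:two}]
By \eqref{eq:grid}, it is enough to prove the second assertion. Let $S$ be a $k$-distance set and put $m:=N(d,k-2)$. By Theorem \ref{thm:petty}, we may assume that $S$ has at least two nonzero distances. Rescale so that the two largest are $1$ and $R>1$.

A subset of $S$ of diameter less than $1$ is a $(k-2)$-distance set. Hence no point of $X$ is interior to more than $m$ of the balls $x+K$ with $x\in S$, and so
\begin{equation}\label{eq:mult}
|C+K|\geq\frac{\#C}{m}\,|K|\qquad\text{for every } C\subseteq S.
\end{equation}
If $R\leq2$, then $S+K$ has diameter at most $3$, and $\#S\leq3^dm$ by \eqref{eq:iso} and \eqref{eq:mult}.

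Suppose that $R>2$. Since no distance lies in $(1,2]$, the relation $\|x-y\|\leq1$ is an equivalence relation on $S$. Points in different classes are at distance exactly $R$. Let $\theta:=\frac12(1+\frac1R)$, and for each class $C$ put
\[
P_C:=\{\theta x-(1-\theta)x'\colon\, x,x'\in C\}.
\]
As $K$ is convex and symmetric, $P_C+K=\theta(C+K)-(1-\theta)(C+K)$. By \eqref{eq:BM} and \eqref{eq:mult},
\begin{equation}\label{eq:class}
|P_C+K|\geq\frac{\#C}{m}\,|K|.
\end{equation}

Let $p=\theta x-(1-\theta)x'\in P_C$ and $q=\theta y-(1-\theta)y'\in P_{C'}$. If $C\neq C'$, then
\[
\|p-q\|\geq\theta\|x-y\|-(1-\theta)\|x'-y'\|=(2\theta-1)R=1.
\]
So $P_C+K$ and $P_{C'}+K$ meet in a null set. On the other hand, for any two classes, equal or not,
\[
\|p-q\|=\Bigl\|\frac{x-y}{R}+(1-\theta)\bigl((x-x')-(y-y')\bigr)\Bigr\|\leq1+2(1-\theta)<2.
\]
Thus $\bigcup_C(P_C+K)$ has diameter less than $3$. Summing \eqref{eq:class} over the classes and using \eqref{eq:iso}, we again obtain $\#S\leq3^dm$.
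\end{proof}

\section{Numerics}\label{sec:numerics}

We close by comparing the bounds whose base does not depend on the dimension. Define
\[
\beta_k:=\sup_{d\geq1}\frac{\log_2N(d,k)}{d}.
\]
Swanepoel's conjecture says that $\beta_k=\log_2(k+1)$, whereas \eqref{eq:old} gives $\beta_k\leq k$. Iterating Theorem \ref{thm:two}, and using Theorem \ref{thm:petty} when $k$ is odd, we obtain
\[
\beta_k\leq r_k:=\begin{cases}\frac k2\log_23&(k\text{ even}),\\[2pt] 1+\frac{k-1}2\log_23&(k\text{ odd}).\end{cases}
\]
Since $\log_23<2$, \emph{the bound $2^{kd}$ is improved by an exponential factor in $d$ for every $k\geq2$}. Next, let $J_k$ be the largest integer satisfying \eqref{eq:J}. The first inequality in \eqref{eq:reduction} gives
\[
\beta_k\leq s_k:=J_k\log_2\bigl(1+2(2k+1)^2\bigr).
\]
Some values are listed below, rounded up to the next integer.

\begin{center}
\begin{tabular}{|r|r|r|r|r|}
\hline
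$k$ & $\log_2(k+1)$ & $r_k$ & $J_k$ & $s_k$\\
\hline
10 & 4 & 8 & 9 & 89\\
100 & 7 & 80 & 28 & 457\\
1000 & 10 & 793 & 89 & 2042\\
10000 & 14 & 7925 & 283 & 8370\\
\hline
100000 & 17 & 79249 & 894 & 32381\\
1000000 & 20 & 792482 & 2828 & 121217\\
\hline
\end{tabular}
\end{center}

The iterated two-distance bound $r_k$ is the better one in the first four rows. For large $k$ it is overtaken by $s_k=O(\sqrt k\log k)$. Finally, Theorem \ref{thm:main} gives $d^{-1}\log_2N(d,k)\leq4d+\log_2(k+1)$, which improves on both whenever $4d<\min\{r_k,s_k\}-\log_2(k+1)$.

\end{document}
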